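\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,mathtools,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rt}{\mathbb{R}^3}
\newcommand{\St}{\mathbb{S}^2}
\newcommand{\haus}{\mathscr{H}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\va}{{\bs a}}
\newcommand{\vb}{{\bs b}}
\newcommand{\ve}{{\bs e}}
\newcommand{\vh}{{\bs h}}
\newcommand{\vm}{{\bs m}}
\newcommand{\vn}{{\bs n}}
\newcommand{\vp}{{\bs p}}
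\newcommand{\vu}{{\bs u}}
\newcommand{\vv}{{\bs v}}
\newcommand{\vw}{{\bs w}}
\newcommand{\vx}{{\bs x}}
\newcommand{\vy}{{\bs y}}
\newcommand{\vz}{{\bs z}}
\newcommand{\vJ}{{\bs J}}
\newcommand{\vS}{{\bs S}}
\newcommand{\vY}{{\bs Y}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Err}{Err}

\title[The scaling law for magnetostrictive cubic ferromagnets]{The scaling law for domain structures in magnetostrictive cubic ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ground state of a large ferromagnetic crystal with three orthogonal easy axes and nonzero magnetostriction, in the small-strain theory with traction-free boundary. For every simply connected Lipschitz body of size $L$ in three dimensions, we prove that the minimal energy is of order $L^{9/4}$, for diffuse as well as for sharp walls. Sharp-interface ground states have mean domain width of order $L^{3/4}$. The energy is thus below the order $L^{5/2}$ of classical closure domains and the order $L^{7/3}$ of branched domains. In two dimensions, our result disproves a conjecture of Venkatraman, Dabade, and James, and shows that the correct exponent in their model is $3/4$ instead of $2/3$.
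\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{Motivation}
A large ferromagnet splits into domains in order to reduce its stray field. The basic quantitative questions are how much energy the resulting pattern stores and how fine it is. In a uniaxial crystal of size $L$, the domains branch towards the boundary, their width in the bulk is of order $L^{2/3}$, and the energy is of order $L^{7/3}$.

Cubic crystals such as iron behave differently, because they can close the magnetic flux using easy directions only. What resists flux closure is magnetostriction: domains magnetized along different axes have different spontaneous strains and, in general, do not fit together. This mechanism goes back to Lifshitz \cite{lifshitz}, see also \cite{hubert.schaefer,kittel}. The classical computation, which balances the wall energy of stripes against the elastic energy of their closure domains, gives a width of order $L^{1/2}$ and an energy of order $L^{5/2}$. Branching lowers the energy to $L^{7/3}$, as in the uniaxial case.

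We show that neither pattern is optimal for large $L$, and we determine the actual scaling of the ground-state energy.

\subsection{The variational model}
We use Brown's theory \cite{brown} at small strains. A body $U\subset\Rt$ carries a displacement $\vu\colon U\to\Rt$ and a magnetization $\vm\colon U\to\St$, and its energy is
\begin{equation}
\label{eq:brown}
\int_U\Big(|D\vm|^2+\Phi(\vm)+Q\big(E\vu-\bs\Lambda(\vm)\big)\Big)\dd\vx+\kappa\int_{\Rt}|\vh_\vm|^2\dd\vx .
\end{equation}
The four terms are the exchange, anisotropy, elastic, and stray-field energy. Here $E\vu$ is the symmetrized gradient, $\bs\Lambda(\vm)$ is the spontaneous strain, and $\vh_\vm\in L^2(\Rt;\Rt)$ is determined by
\begin{equation}
\label{eq:maxwell}
\curl\vh_\vm=\bs0,\qquad \dv(\vh_\vm+\one_U\vm)=0\qquad\text{in $\Rt$.}
\end{equation}
In the sharp-interface version of the model, $\vm$ is restricted to the easy directions and the first two terms are replaced by a weighted area of the walls. We fix the material and take $U=L\Omega$ with $L$ large. After rescaling to $\Omega$, the wall energy per unit area is of order $\eps=1/L$, and an energy of order $L^{3-\alpha}$ becomes one of order $\eps^\alpha$.

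\subsection{Review of the most relevant literature}
The sharp-interface model was derived by $\Gamma$-convergence in \cite{abv} for rigid bodies. Bresciani and Friedrich \cite{bf} derived it for deformable bodies, starting from large strains, and proved regularity of the walls in the uniaxial case. Their work is our starting point. It leaves open which domain patterns the limiting energy selects.

For uniaxial materials, the law $\eps^{2/3}$ is due to Choksi, Kohn, and Otto \cite{ck,cko}, and was refined in \cite{ov,rr}. It is the counterpart of the result of Kohn and M\"uller \cite{km} on branched twins, for which we also refer to \cite{cm} in general domains. For rigid cubic materials, James and Kinderlehrer \cite{jk} showed that the minimum is attained when exchange is neglected. The macroscopic behavior of large magnetostrictive bodies is described by the theory of DeSimone and James \cite{dj}, which does not retain the size of the domains.

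The closest results are those of Dabade, Venkatraman, and James \cite{dvj,vdj}, on a two-dimensional square with the two diagonals as easy axes. They construct zig-zag patterns with energy $\eps^{2/3}$. They prove a matching lower bound for magnetizations that use the two axes in equal proportion on every horizontal and vertical line, and they conjecture that this restriction can be removed (see \cite[Theorem 1.1]{vdj} and the paragraph following it).

The elastic part of our problem is the geometrically linear cubic-to-tetragonal three-well problem. Its stress-free states are locally laminates by a theorem of Dolzmann and M\"uller \cite{dm}. Capella and Otto \cite{co1,co2} proved that states with energy much smaller than $\eps^{2/3}$ are close to laminates, and Simon \cite{simon} analyzed the regime $\eps^{2/3}$.

\subsection{Contributions of the paper}
Theorem \ref{thm:main} states that the minimal energy is of order $L^{9/4}$, that is, $\eps^{3/4}$ after rescaling. It holds in every simply connected Lipschitz body, with no restriction on the competitors. Corollary \ref{cor:width} gives the size of the domains, and Corollary \ref{cor:planar} disproves the conjecture of \cite{vdj}.

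The upper bound, Theorem \ref{thm:upper}, comes from the following pattern. Most of the body is magnetized along a single axis, in stripes of width $r$ that cost $\eps/r$. The flux is closed inside thin slabs, which are parallel to a twin plane and cross the whole body. The mean strain of such a slab is compatible with its surroundings. The closure domains in it are finely twinned and cost only $\eps^{2/3}r^{1/3}$. The two costs balance for $r=\eps^{1/4}$.

The lower bound follows from an inequality between wall area, stress, and stray field, Theorem \ref{thm:lower}. If it failed, then at a suitable scale $r$ the magnetization would be almost parallel to a divergence-free laminate $\vb$. Let $T$ be the normalized magnetic flux through a tube of radius $r$ around a zig-zag line of $\vb$. The field $T^2\vb$ is almost divergence free. It is close to $\vb$ inside the body, where walls are sparse, and it vanishes outside. Gluing these fields and passing to the limit, we obtain a divergence-free field that is tangent to the boundary but has nonzero flux through a plane section. This is impossible in a simply connected body.

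\subsection{Comments and outlook}
The local errors in this argument have to be summed. We therefore need a version of the theorem of Capella and Otto in which the distance to a laminate is \emph{linear} in the energy, and we prove it in Proposition \ref{prop:rigidity}. Passing from $T$ to $T^2$ is a renormalization in the spirit of \cite{dl}, and the choice of signs from large to small scales is inspired by \cite{bbm}. The construction uses the branching of \cite{km} as a building block, and twinned flux-closure domains appear already in \cite{dvj}.

Neither magnetostriction nor simple connectedness can be dropped from Theorem \ref{thm:main}, see Subsection \ref{subsec:examples}. The lower bound holds a fortiori under boundary conditions such as those in \cite{bf}, whereas the construction uses the freedom of the boundary. The construction also applies to crystals with easy axes along the cube diagonals, such as nickel and Terfenol-D, but we do not prove the lower bound for them. We do not address large strains, or the dependence of the constants on the material parameters.

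\subsection{Structure of the paper}
Section \ref{sec:main} contains the assumptions and the statements. Section \ref{sec:prelim} develops the tools, and Section \ref{sec:proofs} proves the main results.

\subsection{Notation}
We write $s\wedge t$ and $s\vee t$ for minimum and maximum, $|A|$ for the Lebesgue measure, $\haus$ for the two-dimensional Hausdorff measure, and $\one_A$ for the indicator function. Open balls are denoted by $B(\vx,\rho)$, and $B_\rho\coloneqq B(\bs0,\rho)$. A dyadic number is an integer power of $2$. For functions of bounded variation we follow \cite{afp}. In particular, $J_\vm$ is the jump set and $\vm^\pm$ are the traces on it. The constants $c,C>0$ may change from one occurrence to the next. They are universal in Subsections \ref{subsec:laminates}--\ref{subsec:saw}, and may depend on $\Omega$ and on the material elsewhere.

\section{Setting and main results}
\label{sec:main}

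\subsection{Setting}
Let $\Omega\subset\Rt$ be a bounded Lipschitz domain, let $d(\vx)\coloneqq\dist(\vx;\partial\Omega)$ for $\vx\in\Rt$, and let
\[
K\coloneqq\{\pm\ve_1,\pm\ve_2,\pm\ve_3\}
\]
be the set of easy directions. We assume the following.
\begin{enumerate}[label=(A\arabic*)]
\item \emph{Cubic anisotropy}: $\Phi\in C^0(\St)$ and $c\dist^2(\vz;K)\le\Phi(\vz)\le C\dist^2(\vz;K)$.
\item \emph{Magnetostriction}: $\bs\Lambda$ is a Lipschitz map from $\St$ to the symmetric matrices, and $\bs\Lambda(\vz)=\lambda\,\vz\otimes\vz+\lambda_0\bs I$ for $\vz\in K$, where $\lambda\ne0$ and $\lambda_0\in\R$.
\item \emph{Positivity}: $Q$ is a positive definite quadratic form on symmetric matrices, $\kappa>0$, and the surface tensions satisfy $\sigma(\va,\va')=\sigma(\va',\va)>0$ for distinct $\va,\va'\in K$.
\end{enumerate}
These assumptions cover the usual constitutive laws for iron, as well as the cubic anisotropy and the spontaneous strain in \cite{bf}.

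For $L\ge1$, let $\mathcal F_L$ be the functional \eqref{eq:brown} with $U=L\Omega$, defined for $\vu\in W^{1,2}(L\Omega;\Rt)$ and $\vm\in W^{1,2}(L\Omega;\St)$. Its sharp-interface counterpart, defined for $\vm\in BV(L\Omega;K)$, is
\[
\mathcal G_L(\vu,\vm)\coloneqq\int_{J_\vm}\sigma(\vm^+,\vm^-)\dd\haus+\int_{L\Omega}Q\big(E\vu-\bs\Lambda(\vm)\big)\dd\vx+\kappa\int_{\Rt}|\vh_\vm|^2\dd\vx .
\]
This is the limiting energy of \cite{bf}, without applied field and without boundary condition. Set $\eps=1/L$ and pass to the maps $\vx\mapsto\vm(L\vx)$ and $\vx\mapsto\lambda^{-1}(\vu(L\vx)/L-\lambda_0\vx)$ on $\Omega$. Then $L^{-3}\mathcal G_L$ is comparable, term by term, to
\begin{equation}
\label{eq:E}
\mathcal E_\eps(\vu,\vm)\coloneqq\eps|D\vm|(\Omega)+\int_\Omega|E\vu-\vm\otimes\vm|^2\dd\vx+\int_{\Rt}|\vh_\vm|^2\dd\vx .
\end{equation}
By the Helmholtz decomposition,
\begin{equation}
\label{eq:dual}
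\|\vh_\vm\|_{L^2}=\min\big\{\|\one_\Omega\vm-\bs\beta\|_{L^2}:\ \bs\beta\in L^2(\Rt;\Rt),\ \dv\bs\beta=0\big\}.
\end{equation}

\subsection{Main results}

\begin{theorem}[Scaling law]
\label{thm:main}
Assume {\rm(A1)--(A3)} and let $\Omega$ be simply connected. Then there are $c,C>0$ such that, for all $L\ge1$,
\[
cL^{9/4}\le\inf\mathcal F_L\le CL^{9/4}\qquad\text{and}\qquad cL^{9/4}\le\inf\mathcal G_L\le CL^{9/4}.
\]
\end{theorem}

This follows from the next two results.

\begin{theorem}[Walls, stress, and stray field]
\label{thm:lower}
Let $\Omega$ be simply connected. There is $c=c(\Omega)>0$ such that all $\vu\in W^{1,2}(\Omega;\Rt)$ and $\vm\in BV(\Omega;K)$ satisfy
\begin{equation}
\label{eq:ineq}
P^3\int_\Omega|E\vu-\vm\otimes\vm|^2\dd\vx+P^2\int_{\Rt}|\vh_\vm|^2\dd\vx\ge c,\qquad\text{where }P\coloneqq1+|D\vm|(\Omega).
\end{equation}
\end{theorem}

In particular, no domain structure with finite wall area is free of both stress and magnetic poles. If $\vm$ uses a single axis, the first term vanishes for an affine $\vu$, and \eqref{eq:ineq} gives back the uniaxial lower bound $\eps^{2/3}$.

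\begin{theorem}[Construction]
\label{thm:upper}
For every bounded Lipschitz domain $\Omega$ there is $C>0$ such that $\inf\mathcal E_\eps\le C\eps^{3/4}$ for all $\eps\in(0,1]$.
\end{theorem}

\begin{corollary}[Size of the domains]
\label{cor:width}
Under the assumptions of Theorem \ref{thm:main}, for every $A>0$ there are $c,C,L_0>0$ such that, if $L\ge L_0$ and $\mathcal G_L(\vu,\vm)\le AL^{9/4}$, then
\[
cL^{3/4}\le\frac{|L\Omega|}{\haus(J_\vm)}\le CL^{3/4}\qquad\text{and}\qquad\int_{L\Omega}Q\big(E\vu-\bs\Lambda(\vm)\big)\dd\vx\ge cL^{9/4}.
\]
\end{corollary}

\begin{corollary}[The planar problem]
\label{cor:planar}
Let $\omega\subset\R^2$ be a bounded, simply connected Lipschitz domain. Define $\mathcal E^{\rm2d}_\eps$ by the two-dimensional versions of \eqref{eq:maxwell} and \eqref{eq:E}, for $\vu\in W^{1,2}(\omega;\R^2)$ and $\vm\in BV(\omega;\{\pm\ve_1,\pm\ve_2\})$. Then $c\eps^{3/4}\le\inf\mathcal E_\eps^{\rm2d}\le C\eps^{3/4}$ for all $\eps\in(0,1]$.
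\end{corollary}

If $\omega$ is a unit square with diagonals along $\ve_1$ and $\ve_2$, then $\mathcal E_\eps^{\rm2d}$ is the functional $\mathcal F_0$ of \cite{vdj}, up to a rotation and an affine change of $\vu$. Hence the lower bound $c\eps^{2/3}$ conjectured there does not hold.

\section{Preliminary results}
\label{sec:prelim}

\subsection{Laminates}
\label{subsec:laminates}

\begin{definition}[Laminate]
Let $\va,\va'\in K$ be orthogonal and $\vn=\va+\va'$. A laminate with normal $\vn$ is a map $\vb(\vx)=\bs f(\vx\cdot\vn)$ on $\Rt$, where $\bs f\colon\R\to\{\va,\va'\}$ is measurable. The mismatch of two vector fields on a set $A$ is
\[
M(\vm,\vb;A)\coloneqq|\{\vx\in A:\ \vm(\vx)\times\vb(\vx)\ne\bs0\}|.
\]
\end{definition}

There are twelve normals, and each determines the pair $\{\va,\va'\}$. We regard the normal as part of the data, which matters when $\vb$ is constant. Note that $\vb\cdot\vn=1$, that $\dv\vb=0$, and that $-\vb$ is a laminate with normal $-\vn$.

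\begin{lemma}[Two laminates]
\label{lem:two}
Let $\vb,\vb'$ be laminates with normals $\vn,\vn'$, let $B=B(\vx_0,\rho)$, and set $M_0\coloneqq M(\vb,\vb';B(\vx_0,4\rho))$.
\begin{enumerate}[label=(\roman*)]
\item If $\vn'\ne\pm\vn$, then $|B\cap\{\vb\ne\va\}|\le CM_0$ for some value $\va$ of $\vb$.
\item In all cases, $|B\cap\{\vb\ne\vb'\}|\wedge|B\cap\{\vb\ne-\vb'\}|\le CM_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $B=B_1$. In (i), the angle between $\vn$ and $\pm\vn'$ is at least $\pi/3$, so there is $\vp\perp\vn'$ with $\vp\cdot\vn=|\vn|$ and $|\vp|\le2/\sqrt3$. The map $\vb'$ is invariant in direction $\vp$. Thus, for each $|s|\le2$, we have $\vb(\vx+s\vp)=\vb(\vx)$ for all $\vx\in B$ outside a set of measure $2M_0$. By Fubini's theorem, there is $\vx\in B$ for which this fails only on a set of $s\in(-2,2)$ of length at most $CM_0$. This gives (i) with $\va=\vb(\vx)$.

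If $\vn'=\pm\vn$, then $\vb=\pm\vb'$, with the same sign, wherever the two are parallel. Otherwise, both are close to constants by (i), and these constants are parallel unless $M_0\ge c$. This gives (ii).
\end{proof}

Let $U$ be open, and let $(\vm_k)$ be $K$-valued maps that are defined on any given compact subset of $U$ for large $k$. We call the sequence \emph{asymptotically laminated} in $U$ if each point of $U$ lies in a ball $B\subset\subset U$ with $\inf_\vb M(\vm_k,\vb;B)\to0$. Such infima are always taken over all laminates.

\begin{lemma}[Twin planes do not end or cross]
\label{lem:planes}
Let $(\vm_k)$ be asymptotically laminated in $U$. Along a subsequence, there are six disjoint sets $\Sigma_\vn=\Sigma_{-\vn}\subset U$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\Sigma_\vn$ is a union of connected components of sections $U\cap\{\vx\cdot\vn=t\}$.
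\item Each $\vx\in U$ lies in a ball $B$ with $M(\vm_k,\vb_k;B)\to0$, where the $\vb_k$ are laminates with normal $\vn$ if $\vx\in\Sigma_\vn$, and equal a fixed element of $K$ if $\vx$ lies in none of the six sets.
\item If $W\subset U$ is open and convex and meets at most one of the six sets, then $\inf_\vb M(\vm_k,\vb;W')\to0$ for all $W'\subset\subset W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $U$ by countably many balls $B^j$ and choose laminates with $M(\vm_k,\vb_k^j;B^j)\to0$. Along a subsequence, the normal $\vn_j$ of $\vb^j_k$ does not depend on $k$, and $\vm_k\otimes\vm_k$ converges locally weakly$^*$ to some $\bs A$. Call $\vx$ \emph{pure} if $\bs A=\ve_i\otimes\ve_i$ near $\vx$ for some $i$. Equivalently, $M(\vm_k,\ve_i;B)\to0$ for a ball $B$ around $\vx$. Let $\Sigma_\vn$ be the set of points that are not pure and lie in some $B^j$ with $\vn_j=\pm\vn$. Then (ii) holds.

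By Lemma \ref{lem:two}(i), a point in two balls with nonparallel normals is pure. So the sets $\Sigma_\vn$ are disjoint. They are relatively open in the closed set of points that are not pure, and hence closed in $U$. In $B^j$, the field $\bs A$, and therefore purity, depends only on $\vx\cdot\vn_j$. Thus $\Sigma_\vn$ meets each section $U\cap\{\vx\cdot\vn=t\}$ in an open and closed subset. This proves (i).

For (iii), let $W$ meet none of the sets other than $\Sigma_\vn$, where $\vn=\va+\va'$. By (ii), $(\vm_k\cdot(\va\times\va'))^2$ converges in $L^1_{\rm loc}(W)$ to a locally constant function, hence to $0$ or to $1$. In the second case take $\vb=\va\times\va'$. In the first case let $g_k\coloneqq(\vm_k\cdot\va)^2$. By (ii) and convexity, $g_k(\cdot+\vp)-g_k\to0$ in $L^1_{\rm loc}(W\cap(W-\vp))$ for every $\vp\perp\vn$. Integrating in $\vp$, we see that $g_k$ differs from its averages over the sections of $W'$ by $o(1)$ in $L^1(W')$. Rounding these averages to $0$ or $1$ defines the required laminates.
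\end{proof}

\subsection{A linear rigidity estimate}

\begin{proposition}[Linear rigidity]
\label{prop:rigidity}
There are $R_0>1$ and $C>0$ with the following property. If $0<\eps\le\rho$, $\vu\in W^{1,2}(B_{R_0\rho};\Rt)$, and $\vm\in BV(B_{R_0\rho};K)$, then there is a laminate $\vb$ with
\[
M(\vm,\vb;B_\rho)\le C\Big(\frac\rho\eps\Big)^{2/3}\Big(\eps|D\vm|(B_{R_0\rho})+\int_{B_{R_0\rho}}|E\vu-\vm\otimes\vm|^2\dd\vx\Big).
\]
\end{proposition}

\begin{proof}
Let $\vu,\vm$ be defined on a ball $B_R$ of large universal radius, let $\ell\coloneqq\eps^{1/3}\le1$, and set
\[
\vS\coloneqq E\vu-\vm\otimes\vm,\qquad\chi_i\coloneqq m_i^2,\qquad e\coloneqq\ell|D\vm|(B_R)+\ell^{-2}\int_{B_R}|\vS|^2\dd\vx .
\]
By scaling, it suffices to prove $M(\vm,\vb;B_c)\le Ce$ for some universal $c>0$. We use Borel representatives and proceed in three steps.

\emph{Step 1 (An alternative in each plane).} Write $\chi=\chi_1$. Let $\vv,\vw\in\{\pm1\}^3$ satisfy $\vv+\vw=2\ve_1$, and fix a parallelepiped containing $B_{100}$ with edges parallel to $\vv$, $\vw$, and $\vv\times\vw$. We claim that there is a Borel set $N$ with $|N|\le Ce$ such that, in each section of the parallelepiped parallel to $\vv$ and $\vw$, the restriction of $\chi$ to the complement of $N$ is constant along all lines of direction $\vv$, or along all lines of direction $\vw$.

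Let the superscript $\ell$ denote mollification at scale $\ell$, so that $0\le\chi^\ell\le1$. Set $f\coloneqq\partial_\vv(\vu^\ell\cdot\vw)$ and $g\coloneqq\partial_\vw(\vu^\ell\cdot\vv)$. Since $(\vm\cdot\vv)^2=(\vm\cdot\vw)^2=1$ and $(\vm\cdot\vv)(\vm\cdot\vw)=2\chi-1$, we have
\begin{equation}
\label{eq:compat}
f+g=4\chi^\ell-2+2\vv\cdot\vS^\ell\vw,\qquad\partial_\vw f=\partial_\vv(\vw\cdot\vS^\ell\vw),\qquad\partial_\vv g=\partial_\vw(\vv\cdot\vS^\ell\vv).
\end{equation}
Call a chord of the parallelepiped of direction $\vv$ or $\vw$ \emph{good} if the integral of $|\vS^\ell|^2+|D\vS^\ell|^2$ over it is at most $c_0$. On a good chord, $\sup|\vS^\ell|+\int|D\vS^\ell|\le C\sqrt{c_0}$. Use coordinates $(\alpha,\beta)$ along $(\vv,\vw)$ in a section. If $c_0$ is small, then \eqref{eq:compat} gives
\begin{equation}
\label{eq:four}
|\chi^\ell(\alpha,\beta)-\chi^\ell(\alpha',\beta)-\chi^\ell(\alpha,\beta')+\chi^\ell(\alpha',\beta')|\le\tfrac1{10}
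\end{equation}
whenever the four sides of this parallelogram lie on good chords. Let $N$ be the union of the chords that are not good and of the set $\{|\chi-\chi^\ell|>\frac1{10}\}$. By Chebyshev's inequality, $|N|\le Ce$.

If both alternatives fail in a section, there are four points outside $N$ with
\[
\chi(\alpha_1,\beta)=1,\quad\chi(\alpha_0,\beta)=0,\quad\chi(\alpha,\beta_1)=1,\quad\chi(\alpha,\beta_0)=0 .
\]
By \eqref{eq:four}, both $\chi^\ell(\alpha_1,\beta_1)-\chi^\ell(\alpha_0,\beta_1)$ and $\chi^\ell(\alpha_0,\beta_1)-\chi^\ell(\alpha_0,\beta_0)$ are at least $\frac7{10}$. Their sum cannot exceed $1$, so the claim holds.

\emph{Step 2 (Each phase is a plane wave).} Apply Step 1 to the pairs $\{\vv,\vw\}=\{(1,1,1),(1,-1,-1)\}$ and $\{\vv',\vw'\}=\{(1,1,-1),(1,-1,1)\}$, and let $N$ be the union of the two exceptional sets. Write $\vx=s\vv'+t\vv+2\tau\ve_1$ and $I\coloneqq(-1,1)$. The planes of constant $s$ are parallel to the first pair, and those of constant $t$ to the second. Let $A$ be the set of $s\in I$ for which the alternative holds with $\vv$, and $A'$ the set of $t\in I$ for which it holds with $\vv'$. These sets are measurable, since their complements are projections of Borel sets.

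Exchanging the names within a pair only changes $\tau$ and the sign of $t$ or of $s$. We may therefore assume $|A|,|A'|\ge1$. In all four cases, $2\tau=\vx\cdot\vn_1$ with $\vn_1\in\{\ve_1\pm\ve_2,\ve_1\pm\ve_3\}$.

For $(s_0,t_0)\in A\times A'$, set $F(\tau)\coloneqq\chi(s_0,t_0,\tau)$. Translations along $\vw=2\ve_1-\vv$ preserve $s$ and $t+\tau$. Hence, unless one of the points involved lies in $N$,
\begin{align}
\chi(s,t,\tau)&=\chi(s,t_0,\tau)=F(\tau)&&\text{if }s\in A,\label{eq:c1}\\
\chi(s,t,\tau)&=\chi(s_0,t,\tau)=F(\tau)&&\text{if }t\in A',\label{eq:c2}\\
\chi(s,t,\tau)&=\chi(s,t_0,\tau+t-t_0)=F(\tau+t-t_0)&&\text{if }s\notin A.\label{eq:c3}
\end{align}
By averaging, we can fix $(s_0,t_0)$ such that these identities hold in $I^2\times(-20,20)$ outside a set of measure $Ce$. Define
\[
\omega_j(p)\coloneqq|I\setminus A|\;|\{\tau\in(-j,j):\ F(\tau+p)\ne F(\tau)\}| .
\]
From \eqref{eq:c2}--\eqref{eq:c3} we get $\int_{A'}\omega_{20}(t-t_0)\dd t\le Ce$.

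Let $|p|\le\frac14$. The three sets $A'$, $A'-p$, $A'-2p$ have measure at least $1$ and lie in an interval of length $\frac52$. So $|A'\cap(A'-ip)|\ge\frac16$ for $i=1$ or $i=2$. Integrating
\[
\omega_{18}(ip)\le\omega_{20}(t-t_0)+\omega_{20}(t+ip-t_0)
\]
over $t$ in this intersection gives $\omega_{18}(ip)\le Ce$. Repeating the shift $8/i$ times gives $\omega_{16}(8p)\le Ce$. Thus $\omega_{16}\le Ce$ on $[-2,2]$. By \eqref{eq:c1} and \eqref{eq:c3}, we conclude that $\chi=F(\tau)$ in $B_1$ outside a set of measure $Ce$.

\emph{Step 3 (Conclusion).} We write $\approx$ for equality on a ball $B_c$ of universal radius outside a set of measure $Ce$. By Step 2 and symmetry, $\chi_i\approx F_i(\vx\cdot\vn_i)$ for $i=1,2,3$, where $F_i$ has values in $\{0,1\}$ and $\vn_i$ is a normal with $\vn_i\cdot\ve_i\ne0$. In particular, $\sum_iF_i(\vx\cdot\vn_i)\approx1$.

Every normal has a vanishing component, so the $\vn_i$ are not all parallel. Thus one of them, say $\vn_3$, is parallel to neither of the others. For $i=1,2$, choose $\vp_i\perp\vn_i$ with $\vp_i\cdot\vn_3=1$. Taking differences with increments $q\vp_1$ and $q\vp_2$, we obtain, uniformly for small $|q|$,
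\[
F_3(\vx\cdot\vn_3)-2F_3(\vx\cdot\vn_3+q)+F_3(\vx\cdot\vn_3+2q)\approx0 .
\]
For values in $\{0,1\}$, this forces the three values to agree. Integrating in $q$, we find $\chi_3\approx1$ or $\chi_3\approx0$. In the first case take $\vb=\ve_3$. In the second case, $F_1(\vx\cdot\vn_1)+F_2(\vx\cdot\vn_2)\approx1$. If $\vn_1$ and $\vn_2$ are not parallel, translations orthogonal to $\vn_2$ show that $\chi_1\approx1$ or $\chi_1\approx0$, and a constant $\vb$ again suffices. If they are parallel, then $\vn_1=\ve_1+\va'$ with $\va'=\pm\ve_2$. We then take $\vb=\ve_1$ where $F_1(\vx\cdot\vn_1)=1$, and $\vb=\va'$ elsewhere.
\end{proof}

\subsection{The flux through a tube}
Let $\vm\in BV(\Omega;K)$ be extended by zero, and fix $r>0$. For a laminate $\vb=\bs f(\vx\cdot\vn)$ with $\vn=\va+\va'$, define
\[
\bs\pi_\vb(\vx)\coloneqq\Big(\vx\cdot\va'-\int_0^{\vx\cdot\vn}\one_{\{\bs f=\va'\}}\dd t,\ \ \vx\cdot(\va\times\va')\Big)\in\R^2 .
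\]
Then $(D\bs\pi_\vb)\vb=\bs0$, and $\vx\mapsto(\vx\cdot\vn,\bs\pi_\vb(\vx))$ is a measure-preserving bi-Lipschitz map of $\Rt$. Exchanging $\va$ and $\va'$, or replacing $\vb$ by $-\vb$, changes only the signs of the components of $\bs\pi_\vb$.

Fix smooth probability densities $\eta$ on $\R$ and $\vartheta$ on $\R^2$, radial and compactly supported in the open unit balls. Set
\[
T_\vb(\vx)\coloneqq\frac1{r^3}\int_{\Rt}\eta\Big(\frac{(\vy-\vx)\cdot\vn}r\Big)\,\vartheta\Big(\frac{\bs\pi_\vb(\vy)-\bs\pi_\vb(\vx)}r\Big)\,\vm(\vy)\cdot\vn\dd\vy,\qquad\vJ_\vb\coloneqq T_\vb^2\,\vb .
\]
The kernel is a probability density supported in $B(\vx,3r)$. Hence $|T_\vb|\le1$, and $\vJ_\vb$ vanishes at distance more than $3r$ from $\Omega$. Moreover, $\vJ_{-\vb}=-\vJ_\vb$. We measure errors by
\[
\Err(\vb;A)\coloneqq M(\vm,\vb;A)+\int_A|\vh_\vm|\dd\vx .
\]
Points outside $\Omega$ do not contribute to the mismatch.

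\begin{lemma}[Almost conserved current]
\label{lem:flux}
Let $\vb,\vb'$ be laminates.
\begin{enumerate}[label=(\roman*)]
\item $\dv\vJ_\vb$ is a function, and $|\dv\vJ_\vb(\vx)|\le Cr^{-4}\Err(\vb;B(\vx,3r))$ for almost all $\vx\in\Rt$.
\item If $B(\vx,16r)\subset\Omega$ and $\vb=\vb'$ on at least half of $B(\vx,r)$, then
\[
\int_{B(\vx,r)}|\vJ_\vb-\vJ_{\vb'}|\dd\vy\le C\big(\Err(\vb;B(\vx,16r))+\Err(\vb';B(\vx,16r))\big).
\]
\item If $B\coloneqq B(\vx,3r)\subset\Omega$, then $|\vJ_\vb(\vx)-\vb(\vx)|\le Cr^{-3}\big(M(\vm,\vb;B)+r|D\vm|(B)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling, let $r=1$. Fix $\vx$ and set $\Theta(\vy)\coloneqq\vartheta(\bs\pi_\vb(\vy)-\bs\pi_\vb(\vx))$. Then $\vm\cdot D\Theta=0$ wherever $\vm\times\vb=\bs0$. Let $g$ be a function with $|g|+|Dg|\le C$ such that $g\Theta$ is supported in $B(\vx,3)$. Testing \eqref{eq:maxwell} with $g\Theta$ gives
\begin{equation}
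\label{eq:tube}
\Big|\int\Theta\,\vm\cdot Dg\dd\vy\Big|\le C\Err(\vb;B(\vx,3)).
\end{equation}

(i) The function $T_\vb$ is a smooth function of $(\vx\cdot\vn,\bs\pi_\vb(\vx))$. Therefore $\vb\cdot DT_\vb(\vx)=-\int\Theta\,\vm\cdot Dg\dd\vy$ with $g(\vy)=\eta((\vy-\vx)\cdot\vn)$. Since $\dv\vJ_\vb=2T_\vb\,\vb\cdot DT_\vb$, the claim follows from \eqref{eq:tube}.

(ii) Let the balls be centered at the origin, and let $e$ be the sum of the two errors. We may assume that $e$ is small. Lemma \ref{lem:two}(ii) and the hypothesis then give $|B_4\cap\{\vb\ne\vb'\}|\le Ce$. In particular, $\vn'\ne-\vn$. It suffices to show that $|T_\vb(\vx)-T_{\vb'}(\vx)|\le Ce$ for $\vx\in B_1$.

If $\vn'=\vn$, the two profiles differ on a set of length at most $Ce$ in $[\vx\cdot\vn-1,\vx\cdot\vn+1]$. So the arguments of $\vartheta$ differ by at most $Ce$, and the claim follows.

If $\vn'\ne\pm\vn$, then by Lemma \ref{lem:two}(i) both laminates equal the same constant $\va$ in $B_4$ outside a set of measure $Ce$. By the previous case, we may replace them by the constant $\va$, taken with the normals $\vn$ and $\vn'$. The function $\Theta$ is now the same for both, and is supported within distance $1$ of the line $\vx+\R\va$. Let $H$ be a primitive of $\eta$ and
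\[
g(\vy)\coloneqq H((\vy-\vx)\cdot\vn)-H((\vy-\vx)\cdot\vn').
\]
On the support of $\Theta$, this function vanishes if $|(\vy-\vx)\cdot\va|\ge2$. The difference of the two values of $T$ equals $\int\Theta\,\vm\cdot Dg\dd\vy$, so \eqref{eq:tube} bounds it by $C\Err(\va;B_4)\le Ce$.

(iii) With respect to the kernel, $1-T_\vb^2(\vx)$ is the mean of $1-(\vm\cdot\vn)^2$ plus the variance of $\vm\cdot\vn$. The first term is at most $CM(\vm,\vb;B)$. The second is at most $C|D\vm|(B)$ by Poincar\'e's inequality.
\end{proof}

\subsection{Branched sawtooth functions}
\label{subsec:saw}
We use the following form of the period-doubling construction. Set $V(t,0)\coloneqq0$ and
\[
V(t,\ell)\coloneqq\dist(t;2^j\Z)\wedge\big(\ell-\dist(t;2^j\Z)\big)\qquad\text{for }2^{j-1}\le\ell\le2^j,\ j\in\Z .
\]
For dyadic $\ell$, both applicable formulas give $\dist(t;\ell\Z)$. The function $V$ is $1$-Lipschitz in each variable, $0\le V\le\ell/2$, and $\partial_tV=\pm1$ for $\ell>0$ and almost all $t$. Moreover, $V(t,\ell)=0$ if $t\in2^j\Z$ and $\ell\le2^j$.

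\begin{lemma}[Cost of branching]
\label{lem:saw}
Let $\ell\colon\Rt\to[0,\infty)$ be $\frac14$-Lipschitz, and set $\phi(\vx)\coloneqq V(x_i,\ell(\vx))$ and $\chi(\vx)\coloneqq(\partial_tV)(x_i,\ell(\vx))$. Then $|D\phi-\chi\ve_i|\le|D\ell|$ almost everywhere in $\{\ell>0\}$. For $\eps>0$ and a bounded open set $A\subset\{\ell>0\}$, the set of $\vx\in A$ such that $\ell(\vx)\le\eps$ or $\chi$ is not almost everywhere constant on $B(\vx,\eps)$ has measure at most
\[
C\int_{A^*}\Big(1\wedge\frac\eps\ell\Big)\dd\vx,\qquad\text{where }A^*\coloneqq\bigcup_{\vx\in A}B(\vx,\ell(\vx)).
\]
\end{lemma}

\begin{proof}
The first claim follows from $|\partial_\ell V|\le1$. In $B(\vx,2\ell(\vx))$, the function $\ell$ varies by a factor of at most $3$. There, $\chi$ is locally constant away from the sets $\{y_i\in2^{j-1}\Z\}$ and $\{y_i\pm\ell(\vy)/2\in2^j\Z\}$ with $2^j$ comparable to $\ell(\vx)$. These consist of a bounded number of uniformly Lipschitz graphs. The set in question therefore fills a fraction at most $C(1\wedge\eps/\ell(\vx))$ of $B(\vx,\ell(\vx))$. Besicovitch's covering theorem concludes the proof.
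\end{proof}

\subsection{Diffuse and sharp walls}
The next comparison uses standard arguments.

\begin{lemma}[Equivalence of the models]
\label{lem:diffuse}
For $\eps=1/L\le1$, we have $c\inf\mathcal E_\eps\le L^{-3}\inf\mathcal F_L\le C(\inf\mathcal E_\eps+\eps)$.
\end{lemma}

\begin{proof}
After rescaling, the first two terms of $L^{-3}\mathcal F_L$ are comparable to
\[
W(\vm)\coloneqq\int_\Omega\big(\eps^2|D\vm|^2+\dist^2(\vm;K)\big)\dd\vx .
\]
Replacing $\vm$ by $\tilde\vm$ changes the square roots of the other two terms by at most $C\|\vm-\tilde\vm\|_{L^2}$.

Let $\vm\in W^{1,2}(\Omega;\St)$. By the coarea formula and Young's inequality, there is $t\in(\frac14,\frac12)$ such that the sets $\{|\vm-\va|<t\}$, $\va\in K$, have total perimeter at most $CW(\vm)/\eps$ in $\Omega$. Set $\tilde\vm\coloneqq\va$ on these sets and $\tilde\vm\coloneqq\ve_1$ elsewhere. Then $\eps|D\tilde\vm|(\Omega)+\|\vm-\tilde\vm\|_{L^2}^2\le CW(\vm)$, which gives the first inequality.

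Conversely, extend $\vm\in BV(\Omega;K)$ by $\ve_1$ and let $\vv$ be its mollification at scale $\eps$. Then $|\vv|\le1$ and $\int_\Omega(\eps^2|D\vv|^2+|\vv-\vm|^2)\dd\vx\le C\eps(|D\vm|(\Omega)+1)$. We project to the sphere as in \cite{hkl}. For $\vp\in B_{1/2}$ and $|\vz|\le1$, let $\bs R_\vp(\vz)$ be the point where the ray from $\vp$ through $\vz$ meets $\St$. Then $|D\bs R_\vp(\vz)|\le C/|\vz-\vp|$, and $|\bs R_\vp(\vz)-\va|\le C|\vz-\va|$ for $\va\in\St$. Since $|\vz-\vp|^{-2}$ is integrable in $\vp$, some regular value $\vp$ of $\vv$ yields a map $\tilde\vm\coloneqq\bs R_\vp\circ\vv\in W^{1,2}(\Omega;\St)$ with $\|D\tilde\vm\|_{L^2}\le C\|D\vv\|_{L^2}$ and $|\tilde\vm-\vm|\le C|\vv-\vm|$. This gives the second inequality.
\end{proof}

\section{Proofs}
\label{sec:proofs}

\subsection{Lower bound}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
We argue by contradiction, in seven steps.

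\emph{Step 1 (Choice of the scale).} Suppose that the left-hand side of \eqref{eq:ineq} is at most $\delta_k^4$ along a sequence $(\vu_k,\vm_k)$, where $0<\delta_k<1$ and $\delta_k\to0$. Set $r_k\coloneqq\delta_k/P_k$, and define a measure concentrated on $\Omega$ by
\[
\mu_k\coloneqq r_k^4|D\vm_k|+|E\vu_k-\vm_k\otimes\vm_k|^2\dd\vx .
\]
We mostly omit the index $k$. We always take $k$ large, and we pass to subsequences without relabeling. We have
\begin{equation}
\label{eq:small}
r\to0,\qquad r|D\vm|(\Omega)\le\delta,\qquad\mu(\Omega)\le2\delta r^3,\qquad\|\vh_\vm\|_{L^2}\le\delta r .
\end{equation}
Apply Proposition \ref{prop:rigidity} with $\eps=r^4$. If $\rho\ge r$ and $B(\vx,R_0\rho)\subset\Omega$, it gives a laminate $\vb$ with
\begin{equation}
\label{eq:rig}
M(\vm,\vb;B(\vx,\rho))\le Cr^{-8/3}\rho^{2/3}\mu(B(\vx,R_0\rho)).
\end{equation}
For fixed $\rho$, the right-hand side tends to zero. So $(\vm_k)$ is asymptotically laminated in $\Omega$.

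Apply Vitali's covering lemma to the balls $B(\vx,\rho)$ with $\rho\ge r$ and $\mu(B(\vx,\rho))>\sqrt\delta\,r^3\rho^2$. We obtain a finite union $Z=\bigcup_jB(\vx_j,5\rho_j)$ with $\rho_j\ge r$ such that
\begin{equation}
\label{eq:Z}
\sum_j\rho_j^2\le2\sqrt\delta,\qquad\mu(B(\vx,\rho))\le\sqrt\delta\,r^3\rho^2\quad\text{for all }\vx\notin Z,\ \rho\ge r .
\end{equation}
Consequently, if $\vx$ lies within a fixed multiple of $\rho$ from $\Rt\setminus Z$, then the right-hand side of \eqref{eq:rig} is at most
\begin{equation}
\label{eq:good}
C\sqrt\delta\,r^{1/3}\rho^{8/3}\le C\sqrt\delta\,\rho^3 .
\end{equation}

\emph{Step 2 (Choice of the signs).} We call a laminate $\vb$ \emph{adapted} to $(\vx,\rho)$ if $B(\vx,4\rho)\subset\subset\Omega$ and $M(\vm,\vb;B(\vx,4\rho))<\theta\rho^3$. By Lemma \ref{lem:two}(ii), we can fix a universal $\theta>0$ such that any two adapted laminates satisfy either $\vb=\vb'$ or $\vb=-\vb'$ on more than nine tenths of $B(\vx,\rho)$. The first alternative is an equivalence relation with exactly two classes, which are exchanged by $\vb\mapsto-\vb$. Being adapted is an open condition on $(\vx,\rho)$, and for fixed $\vb,\vb'$ the alternative is locally constant. The classes therefore form a double cover of the open set $\mathcal U$ of pairs $(\vx,\rho)$ that admit an adapted laminate.

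Since $\Omega$ is Lipschitz, there are $s_0>0$ and a bounded smooth vector field $\bs\xi$ such that
\[
\vx+s\bs\xi(\vx)\in\Omega\quad\text{and}\quad d(\vx+s\bs\xi(\vx))>4R_0s\qquad\text{for all }\vx\in\Omega,\ s\in[0,s_0].
\]
Indeed, it suffices to glue the inward vertical directions of finitely many charts by a partition of unity and to multiply by a large constant. Set $R_1\coloneqq18R_0+\|\bs\xi\|_\infty$ and
\[
\Gamma(\vx,s)\coloneqq(\vx+s\bs\xi(\vx),\,s\vee r),\qquad\mathcal D\coloneqq\{(\vx,s)\in\Omega\times[0,s_0]:\ \Gamma(\vx,s')\in\mathcal U\text{ for all }s'\in[s,s_0]\}.
\]
By \eqref{eq:small}, \eqref{eq:rig}, and \eqref{eq:good}, the following holds for large $k$:
\begin{enumerate}[label=(D\arabic*)]
\item $\mathcal D$ contains $\Omega\times[s_1,s_0]$, for any $s_1\in(0,s_0]$ fixed in advance;
\item $\mathcal D$ contains every $(\vx,s)\in\Omega\times[0,s_0]$ such that $B(\vx,2r)\not\subset Z$ and either $s\ge r$ or $d(\vx)>R_1r$.
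\end{enumerate}
The set $\mathcal D$ is relatively open in $\Omega\times[0,s_0]$ and deformation retracts onto $\Omega\times\{s_0\}$. So it is simply connected, and $\Gamma|_{\mathcal D}$ lifts to the double cover. Fix a lift. We call $\vb$ \emph{positive} at $(\vx,s)\in\mathcal D$ if it is adapted to $\Gamma(\vx,s)$ and belongs to the class selected by the lift. Uniqueness of lifts gives:
\begin{enumerate}[label=(D\arabic*),start=3]
\item if $\vb$ is adapted to $\Gamma(\vx,s)$ for all $(\vx,s)$ in a connected subset of $\mathcal D$, then one of $\pm\vb$ is positive on the whole subset.
\end{enumerate}

\emph{Step 3 (A global current).} Let $R_2\coloneqq R_1+4$ and $\Omega_r\coloneqq\{\vx\in\Omega:d(\vx)>R_2r\}$. Define
\begin{gather*}
\mathcal Z\coloneqq\{\vz\in r\Z^3\cap\Omega:\ \vz\notin Z,\ d(\vz)>(R_1+2)r\},\\
e(\vx)\coloneqq r^{-2}\mu(B(\vx,R_2r))+\int_{B(\vx,R_2r)}|\vh_\vm|\dd\vy .
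\end{gather*}
By \eqref{eq:small}, $\sum_{\vz\in\mathcal Z}e(\vz)\le C\delta r$. For $\vz\in\mathcal Z$, let $\vb_\vz$ be given by \eqref{eq:rig} on $B(\vz,18r)$. For all $\vx\in B(\vz,2r)$, we have $\Err(\vb_\vz;B(\vx,16r))\le Ce(\vx)$, and $\vb_\vz$ is adapted to $(\vx,r)$ by \eqref{eq:good}. By (D2)--(D3), we may assume that $\vb_\vz$ is positive on $B(\vz,2r)\times\{0\}$.

Take a smooth partition of unity $(\varphi_\vz)_{\vz\in r\Z^3}$ with $\varphi_\vz$ supported in $B(\vz,r)$ and $|D\varphi_\vz|\le C/r$, and set
\[
\vJ\coloneqq\sum_{\vz\in\mathcal Z}\varphi_\vz\vJ_{\vb_\vz},\qquad\text{so that }|\vJ|\le1 .
\]
If $\vx\in\Omega_r$, $B(\vx,2r)\cap Z=\emptyset$, and $\vb$ is positive at $(\vx,0)$, then Lemma \ref{lem:flux}(ii) gives
\begin{equation}
\label{eq:compare}
\int_{B(\vx,r)}|\vJ-\vJ_\vb|\dd\vy\le C\big(\Err(\vb;B(\vx,16r))+e(\vx)\big).
\end{equation}

We claim that
\begin{equation}
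\label{eq:div}
\int_{\Omega_r}|\dv\vJ|\dd\vx\le\frac Cr\sum_{\vz\in\mathcal Z}e(\vz)+C\sum_j\rho_j^2\longrightarrow0 .
\end{equation}
The term $\sum\varphi_\vz\dv\vJ_{\vb_\vz}$ is controlled by Lemma \ref{lem:flux}(i). Consider the term $\sum D\varphi_\vz\cdot\vJ_{\vb_\vz}$ at $\vx\in\Omega_r$. It vanishes if $B(\vx,r)\subset Z$. If $B(\vx,r)\cap Z=\emptyset$, it equals $\sum D\varphi_\vz\cdot(\vJ_{\vb_\vz}-\vJ_{\vb_{\vz'}})$ for any $\vz'\in\mathcal Z\cap B(\vx,r)$. All the laminates occurring here are positive at $(\vz',0)$, so Lemma \ref{lem:flux}(ii) bounds the contribution of such points in $B(\vz',r)$ by $Ce(\vz')/r$. The remaining points lie within distance $r$ of $\partial Z$. They have measure at most $Cr\sum\rho_j^2$, and the integrand there is at most $C/r$. This proves \eqref{eq:div}.

\emph{Step 4 (The current in the interior).} Let $B'\subset\subset B\subset\subset\Omega$ be balls, and let $\vb=\vb_k$ be laminates with $M(\vm,\vb;B)\to0$. We show that, after replacing some $\vb_k$ by $-\vb_k$,
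\begin{equation}
\label{eq:ident}
\vJ_k-\vb_k\to\bs0\quad\text{in }L^1(B';\Rt).
\end{equation}
Fix a ball $B''$ with $B'\subset\subset B''\subset\subset B$, and fix $s_1\in(0,s_0]$ such that $B(\vx+s\bs\xi(\vx),4s_1)\subset B$ for all $\vx\in B''$ and $s\le s_1$. By (D1) and (D3), we may assume that $\vb$ is positive on $B''\times\{s_1\}$.

Apply the weak-type maximal inequality to the indicator function of the mismatch set in $B$. It shows that, for all $\vx\in B''$ outside a set of measure $o(1)$, the laminate $\vb$ is adapted to $\Gamma(\vx,s)$ for every $s\in[0,s_1]$. By \eqref{eq:Z}, we also have $B(\vx,2r)\cap Z=\emptyset$ outside a set of measure $o(1)$. At the remaining points, $\vb$ is positive at $(\vx,0)$ by (D2)--(D3), so \eqref{eq:compare} holds. We integrate it in $\vx$, divide by $r^3$, and use $|\vJ-\vJ_\vb|\le2$ for the exceptional points. This gives $\vJ-\vJ_\vb\to\bs0$ in $L^1(B';\Rt)$. Now \eqref{eq:ident} follows from Lemma \ref{lem:flux}(iii) and \eqref{eq:small}.

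\emph{Step 5 (Laminates at the boundary).} We claim that, along a subsequence, for $\haus$-almost every $\vy\in\partial\Omega$ and every integer $R\ge1$,
\begin{gather}
B(\vy,Rr)\cap Z=\emptyset\ \text{ for large }k,\qquad r^{-2}\mu(B(\vy,Rr))+\int_{B(\vy,Rr)}|\vh_\vm|\dd\vx=o(r^3),\label{eq:b1}\\
g_k^R(\vy)\coloneqq r^{-3}\inf_\vb M(\vm,\vb;B(\vy,Rr))\to0.\label{eq:b2}
\end{gather}
The set of $\vy\in\partial\Omega$ with $B(\vy,Rr)\cap Z\ne\emptyset$ has area at most $CR^2\sqrt\delta$. By Fubini's theorem and \eqref{eq:small}, the integral over $\partial\Omega$ of the second quantity in \eqref{eq:b1} is at most $CR^2\delta r^3$. A diagonal argument gives \eqref{eq:b1}. For \eqref{eq:b2}, it suffices in the same way to show that $g_k^R\to0$ in $L^1(\partial\Omega)$ for fixed $R$.

Let $\vy$ be a point where \eqref{eq:b1} holds and $\partial\Omega$ has a tangent plane. The boundaries of $(\Omega-\vy)/r_k$ converge, locally uniformly as graphs, to the boundary of an open half-space $H$. By \eqref{eq:rig} and \eqref{eq:b1}, the maps $\vm_k(\vy+r_k\,\cdot)$ are asymptotically laminated in $H$. We show that
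\begin{equation}
\label{eq:average}
\limsup_{k\to\infty}\frac1{(Ar)^2}\int_{\partial\Omega\cap B(\vy,Ar)}g_k^R\dd\haus\le\frac{C(\vy,R)}A\qquad\text{for all }A\ge1 .
\end{equation}
Take a subsequence realizing the upper limit and apply Lemma \ref{lem:planes} in $H$. Let $X$ be the set of $\vp\in\partial H$ such that $B(\vp,R)$ meets two different sets $\Sigma_\vn$ and $\Sigma_{\vn'}$.

Two such sets are disjoint unions of full plane sections of $H$. Two nonparallel planes that meet $H$ can be disjoint in $H$ only if their common line is parallel to $\partial H$ and neither plane is. Hence, in suitable orthonormal coordinates, $H=\{q_3>0\}$, and the planes of the two families are
\[
\{q_1=\gamma+\alpha q_3\}\qquad\text{and}\qquad\{q_1=\gamma'+\alpha'q_3\},
\]
where $\alpha<\alpha'$ depend only on $H$, $\vn$, and $\vn'$. Disjointness forces $\gamma\le\gamma'$ for all the planes that occur, so some $\gamma_*$ separates the two families. If $B(\vp,R)$ meets both, then the first coordinate of $\vp$ differs from $\gamma_*$ by at most $(1+|\alpha|+|\alpha'|)R$. Thus $X$ is contained in at most fifteen strips of width $C(\vy)R$.

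If $\vp\in\partial H\setminus X$, then Lemma \ref{lem:planes}(iii) with $W=B(\vp,R)\cap H$ gives $g^R_k(\vy+r_k\vp_k)\to0$ whenever $\vp_k\to\vp$. Since $g_k^R\le|B_R|$, Fatou's lemma for upper limits in a boundary chart yields \eqref{eq:average}.

By Fubini's theorem, $\int_{\partial\Omega}g_k^R\dd\haus$ is at most $C$ times the integral in $\vy$ of the averages in \eqref{eq:average}. These averages are bounded by $CR^3$. Letting first $k\to\infty$ and then $A\to\infty$, we obtain $g_k^R\to0$ in $L^1(\partial\Omega)$.

\emph{Step 6 (No flux through the boundary).} Let $\bar\vJ$ be a weak$^*$ limit of $(\vJ_k)$ in $L^\infty(\Omega;\Rt)$. We prove that
\begin{equation}
\label{eq:noflux}
\int_\Omega\bar\vJ\cdot D\phi\dd\vx=0\qquad\text{for all }\phi\in W^{1,1}(\Omega).
\end{equation}
By density, let $\phi\in C^1_{\rm c}(\Rt)$. Let $\zeta\coloneqq(d/r-R_2)\wedge1$ in $\Omega_r$ and $\zeta\coloneqq0$ elsewhere. By \eqref{eq:div}, $\int\vJ\cdot D(\zeta\phi)\dd\vx\to0$. So it suffices to show that $\int\phi\,\vJ\cdot D\zeta\dd\vx\to0$.

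Fix $R\ge2(R_2+2)$. For $\vy\in\partial\Omega$ and $d(\vx)<Rr/2$, set
\[
\psi_\vy(\vx)\coloneqq\frac{(Rr-|\vx-\vy|)_+}{\int_{\partial\Omega}(Rr-|\vx-\vy'|)_+\dd\haus(\vy')},\qquad I_k(\vy)\coloneqq\int\psi_\vy\phi\,\vJ\cdot D\zeta\dd\vx .
\]
Then $\psi_\vy\le C(Rr)^{-2}$ and $|D\psi_\vy|\le C(Rr)^{-3}$. The set $B(\vy,Rr)\cap\{d\le(R_2+1)r\}$ has measure at most $CR^2r^3$. Hence $|I_k|\le C$, and $\int\phi\,\vJ\cdot D\zeta\dd\vx=\int_{\partial\Omega}I_k\dd\haus$.

Let $\vy$ be as in Step 5. The set $\Omega\cap B(\vy,Rr)$ lies in a connected set $G\subset\Omega\cap B(\vy,CRr)$. Choose an integer $R'$ much larger than $CR$, and laminates $\vb=\vb_k$ with $M(\vm,\vb;B(\vy,R'r))=o(r^3)$. By \eqref{eq:b1} and (D2), the connected set
\[
(G\times\{r\})\cup\big((\Omega_r\cap B(\vy,Rr))\times[0,r]\big)
\]
lies in $\mathcal D$, and $\vb$ is adapted along it. By (D3), we may assume that $\vb$ is positive on it. Covering $\Omega_r\cap B(\vy,Rr)$ by boundedly many balls of radius $r$ centered in it, we infer from \eqref{eq:compare} and \eqref{eq:b1} that $\int_{\Omega_r\cap B(\vy,Rr)}|\vJ-\vJ_\vb|\dd\vx=o(r^3)$. So we may replace $\vJ$ by $\vJ_\vb$ in $I_k(\vy)$, up to an error $o(1)$.

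The field $(1-\zeta)\vJ_\vb$ is supported in $\{d\le(R_2+1)r\}$. Integrating by parts in $\Rt$, we get
\[
\int\psi_\vy\phi\,\vJ_\vb\cdot D\zeta\dd\vx=\int(1-\zeta)\,\vJ_\vb\cdot D(\psi_\vy\phi)\dd\vx+\int(1-\zeta)\,\psi_\vy\phi\,\dv\vJ_\vb\dd\vx .
\]
The first term on the right is bounded by $C/R$. The second is $o(1)$, because $|\dv\vJ_\vb|=o(1/r)$ on $B(\vy,Rr)$ by Lemma \ref{lem:flux}(i). Therefore $\limsup_k|I_k(\vy)|\le C/R$ for almost every $\vy$, with $C$ independent of $\vy$ and $R$. Integrating in $\vy$ and letting $R\to\infty$ proves \eqref{eq:noflux}.

\emph{Step 7 (Contradiction).} Apply Lemma \ref{lem:planes} in $\Omega$. If all the sets $\Sigma_\vn$ are empty, then \eqref{eq:ident} shows that $\bar\vJ$ is locally constant with values in $K$. It is then a nonzero constant, which contradicts \eqref{eq:noflux} for linear $\phi$.

Otherwise, some $\Sigma_\vn$ contains a component $\Pi$ of a section $\Omega\cap\{\vx\cdot\vn=t\}$. By Lemma \ref{lem:planes}(ii) and \eqref{eq:ident}, $\bar\vJ\cdot\vn$ is equal to one of the constants $\pm1$ near each point of $\Pi$. As $\Pi$ is connected, we may assume that $\bar\vJ\cdot\vn=1$ on an open set $O\supset\Pi$.

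Let $\bs\nu\coloneqq\vn/\sqrt2$. The measure $\bs\nu\,\haus\llcorner\Pi$ is curl free in $\Omega$, because locally it is either zero or the gradient of the indicator function of a half-space. Since $\Omega$ is simply connected and Lipschitz, this measure equals $Dw$ for some $w\in BV(\Omega)$. Take smooth $w_j\to w$ in $L^1(\Omega)$ with $\int_\Omega|Dw_j|\dd\vx\to\haus(\Pi)$, see \cite[Theorem 3.9]{afp}. By strict convergence,
\[
\int_\Omega\big(|Dw_j|-\bs\nu\cdot Dw_j\big)\dd\vx\to0,\qquad\int_{\Omega\setminus O}|Dw_j|\dd\vx\to0 .
\]
The first limit and the identity $|\vp-|\vp|\bs\nu|^2=2|\vp|(|\vp|-\bs\nu\cdot\vp)$ imply that $Dw_j-|Dw_j|\bs\nu\to\bs0$ in $L^1$. Hence \eqref{eq:noflux} gives
\[
0=\lim_{j\to\infty}\int_\Omega\bar\vJ\cdot Dw_j\dd\vx=\frac{\haus(\Pi)}{\sqrt2}>0,
\]
which is a contradiction.
\end{proof}

\subsection{Upper bound}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
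By monotonicity, we may assume that $\eps=r^4$ with $r\le1$ dyadic. We use only two easy axes. Two nonparallel unit vectors and their opposites take the form $(\pm\alpha,\pm\beta,0)$ in suitable orthonormal coordinates. On this set, $\vm\otimes\vm$ is a constant matrix plus $2m_1m_2\sym(\ve_1\otimes\ve_2)$. We absorb the constant matrix into $\vu$ and rescale the coordinates and the components of the fields. By \eqref{eq:dual}, it then suffices to find $\vm$ with values in $\{(\pm1,\pm1,0)\}$, a displacement $\vu$, and a divergence-free field $\bs\beta$ with
\begin{equation}
\label{eq:goal}
\eps|D\vm|(\Omega)+\int_\Omega|E\vu-m_1m_2\sym(\ve_1\otimes\ve_2)|^2\dd\vx+\int_{\Rt}|\one_\Omega\vm-\bs\beta|^2\dd\vx\le Cr^3 .
\end{equation}
We proceed in four steps, using repeatedly that $|\{d<s\}|\le Cs$ for bounded $s$.

\emph{Step 1 (Slabs, stripes, and closure domains).} For dyadic $a\in[r,1]$, let $w(a)$ be the largest dyadic number not exceeding $ra^{3/4}/4$. For $t\in r\Z$, let $a_t$ be the largest dyadic $a\le1$ with $t\in a\Z$. Set
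\[
w_t\coloneqq w(a_t),\qquad S_t\coloneqq\{|x_2-t|<w_t\}.
\]
These slabs are disjoint. Let $\bar u(x_2)$ be a Lipschitz function with derivative $0$ in the slabs and $1$ outside them. The map $\bar\vY(\vx)\coloneqq\vx-\bar u(x_2)\ve_1$ is uniformly bi-Lipschitz, and it is a translation on each slab.

Consider the open dyadic cubes with side in $[r,1]$ that are contained in
\[
\{\vy\in\bar\vY(\Omega):\ \dist(\vy;\bar\vY(\partial\Omega))>r\},
\]
and let $\mathcal Q$ be the family of the maximal ones. By maximality, the preimage under $\bar\vY$ of the closure of a cube in $\mathcal Q$ of side $a$ lies in $\{d<C_1a\}$, for a fixed $C_1\ge1$. So there are at most $Ca^{-2}$ such cubes. On each of them, set
\[
\Psi(\vy)\coloneqq\dist(y_1;w(a)\Z)\wedge\dist(y_2;a\Z).
\]
This stream function vanishes on the four faces parallel to $\ve_3$. The set where the second distance is strictly smaller than the first consists of triangular prisms, on each of which $D\Psi=\pm\ve_2$. In the rest of the cube, $D\Psi=\pm\ve_1$. Each prism lies within distance $w(a)/2$ of a face contained in a plane $\{y_2=t\}$ with $a_t\ge a$, and hence in $S_t$. Let $P_t$ be the union of the preimages under $\bar\vY$ of all prisms in $S_t$. Set $\delta_t\coloneqq\dist(\cdot\,;\partial P_t)$, with $\delta_t\coloneqq\infty$ if $P_t$ is empty.

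\emph{Step 2 (A geometric estimate).} Let $S_t^*\coloneqq\{|x_2-t|<2w_t,\ \dist(\vx;\Omega)<1\}$. We claim that
\begin{equation}
\label{eq:geom}
\sum_t\int_{S_t^*}\delta_t^{-2/3}\dd\vx\le Cr^{1/3}.
\end{equation}
Fix $a$, write $w=w(a)$, and let $\sum'$ denote the sum over those $t$ with $a_t=a$. These values of $t$ are $a$-separated. Thus, for $\tau\in\R$ and bounded $s\ge a$,
\begin{equation}
\label{eq:slices}
{\sum}'\haus(\{x_2=t+\tau\}\cap\{d<s\})\le a^{-1}|\{d<2s\}|\le Cs/a .
\end{equation}
Cubes with a face on one of these planes have side at most $a$. So the corresponding sets $P_t$ lie in $\{d<C_1a\}$, and by \eqref{eq:slices} the total area of the faces is at most $C$. For a face of side $a'$ and for $s\le r$, the $s$-neighborhood of the boundaries of its prisms has measure at most $C(a')^2s$. Hence $\sum'|\{\delta_t<s\}|\le Cs$ for $s\le r$.

It follows that the sets $\{\delta_t<w\}$ contribute at most $Cw^{1/3}$ to $\sum'\int_{S_t^*}\delta_t^{-2/3}\dd\vx$. By \eqref{eq:slices}, the sets $\{\delta_t\ge w,\ d<2C_1a\}$ contribute at most $Cw^{-2/3}w$. On $\{d\ge2C_1a\}$ we have $\delta_t\ge d/2$. Decomposing this set dyadically according to the size of $d$ and using \eqref{eq:slices}, we bound its contribution by $Cw/a$. Finally,
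\[
\sum_a\Big(w(a)^{1/3}+\frac{w(a)}a\Big)\le\sum_a\big(r^{1/3}a^{1/4}+ra^{-1/4}\big)\le C(r^{1/3}+r^{3/4}),
\]
which proves \eqref{eq:geom}.

\emph{Step 3 (Definition of the fields).} Set $g(s)\coloneqq\frac14(s\wedge\eps^{1/3}s^{2/3})$ and $\ell_t\coloneqq w_t\wedge g(\delta_t)$. Define
\[
u_1\coloneqq\bar u+V(x_2,\ell_t),\qquad\chi\coloneqq(\partial_tV)(x_2,\ell_t)\qquad\text{in }S_t\setminus P_t,
\]
where $\partial_tV$ is, as before, the derivative in the first variable. Set $u_1\coloneqq\bar u$ elsewhere, and $\chi\coloneqq1$ outside the slabs. The term $V(x_2,\ell_t)$ vanishes on $\partial P_t$. It also vanishes on $\partial S_t$, because $t\pm w_t\in w_t\Z$. So $u_1$ is uniformly Lipschitz, with $|\partial_1u_1|\le\frac14$ and $|u_1-\bar u|\le r/4$. Thus $\vY(\vx)\coloneqq\vx-u_1(\vx)\ve_1$ is a uniformly bi-Lipschitz map of $\Rt$ onto itself. It agrees with $\bar\vY$ on each $P_t$, and $\vY(\Omega)$ contains all cubes in $\mathcal Q$.

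The remaining boundary layer is $A\coloneqq\vY(\Omega)\setminus\bigcup_{q\in\mathcal Q}\bar q$. Set $\delta_A\coloneqq\dist(\cdot\,;\partial A)$ and $\ell_A\coloneqq g(\delta_A)$. Extend $\Psi$ by $V(y_1,\ell_A(\vy))$ in $A$ and by zero outside $\vY(\Omega)$. The set $A$ lies within distance $Cr$ of $\vY(\partial\Omega)$, and $\partial A$ is covered by $\vY(\partial\Omega)$ and at most $Cr^{-2}$ squares of side $r$. Hence $\delta_A\le Cr$ in $A$, and $|\{\delta_A<s\}|\le Cs$ for $s\le Cr$. This gives
\begin{equation}
\label{eq:geomA}
\int_A\delta_A^{-2/3}\dd\vy\le Cr^{1/3}.
\end{equation}

Let $\tau\coloneqq\partial_1\Psi$ in the cubes, outside the prisms, and $\tau\coloneqq(\partial_tV)(y_1,\ell_A)$ in $A$. In $P_t$, let $\varsigma\coloneqq-(\partial_2\Psi)\circ\vY$, which is a constant sign on each prism, and $\phi\coloneqq V(x_1,\ell_t)$. Set $\phi\coloneqq0$ and $\varsigma\coloneqq0$ elsewhere. We define
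\[
\vm\coloneqq\begin{cases}\big(\varsigma,\,(\partial_tV)(x_1,\ell_t),\,0\big)&\text{in }P_t,\\(\tau\circ\vY)\,(\chi,1,0)&\text{in the rest of }\Omega,\end{cases}
\]
and
\[
\vu\coloneqq(u_1,\varsigma\phi,0),\qquad\psi\coloneqq\Psi\circ\vY+\phi,\qquad\bs\beta\coloneqq(-\partial_2\psi,\partial_1\psi,0).
\]
The map $\vu$ is Lipschitz. For almost every $x_3$, the function $\psi$ is Lipschitz in $(x_1,x_2)$, and it vanishes outside $\Omega$. Hence $\dv\bs\beta=0$.

\emph{Step 4 (Energy estimate).} In $P_t$, we have $Du_1=\bs0$ and $\bs\beta=(\varsigma-\partial_2\phi,\partial_1\phi,0)$. In the rest of $\Omega$, we have $Du_2=\bs0$ and
\[
\bs\beta=\big((\partial_1\Psi)\circ\vY\big)\,(\partial_2u_1,\,1-\partial_1u_1,\,0)-\big((\partial_2\Psi)\circ\vY\big)\,\ve_1 .
\]
Lemma \ref{lem:saw} therefore gives, almost everywhere in $\Omega$,
\[
|E\vu-m_1m_2\sym(\ve_1\otimes\ve_2)|+|\vm-\bs\beta|\le C\sum_t\one_{S_t}|D\ell_t|+C(\one_A|D\ell_A|)\circ\vY .
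\]
By the choice of $g$,
\[
|D\ell_t|^2+\Big(1\wedge\frac\eps{\ell_t}\Big)\le C\Big(\frac\eps{w_t}+\Big(\frac\eps{\delta_t}\Big)^{2/3}\Big),\qquad|D\ell_A|^2+\Big(1\wedge\frac\eps{\ell_A}\Big)\le C\Big(\frac\eps{\delta_A}\Big)^{2/3}.
\]
At most $C/r$ of the sets $S_t^*$ are nonempty, and $|S_t^*|\le Cw_t$. By \eqref{eq:geom} and \eqref{eq:geomA}, the integrals of the right-hand sides over the sets $S_t^*$ and $A$ add up to at most
\begin{equation}
\label{eq:total}
C\Big(\frac\eps r+\eps^{2/3}r^{1/3}\Big)\le Cr^3 .
\end{equation}
This bounds the two integrals in \eqref{eq:goal}.

It remains to stop the branching at scale $\eps$. Let $N$ be the set of $\vx\in\Omega$ such that $d(\vx)\le\eps$ or $\vm$ is not almost everywhere constant on $B(\vx,\eps)$. The branched walls, together with $\partial P_t$ and $\partial A$, contribute at most $Cr^3$ to $|N|$. This follows from \eqref{eq:total} and Lemma \ref{lem:saw}, applied with $C\eps$ in place of $\eps$. The boundary of $\Omega$ and the faces of the slabs contribute at most $C\eps/r$. The faces of the cubes and the walls between their stripes contribute at most
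\[
C\eps\sum_aa^{-2}\,\frac{a^3}{w(a)}\le\frac{C\eps}r\sum_aa^{1/4}\le\frac{C\eps}r .
\]
Thus $|N|\le Cr^3$.

Cover $\Omega$ by a grid of cubes of side $\eps/4$. Keep $\vm$ on the cubes that meet $\Omega\setminus N$, and replace it by $(1,1,0)$ on the others. Adjacent cubes of the first kind carry the same constant value, and there are at most $Cr^3\eps^{-3}$ cubes of the second kind. The resulting map $\tilde\vm$ therefore satisfies $\eps|D\tilde\vm|(\Omega)+\|\tilde\vm-\vm\|^2_{L^2}\le Cr^3$, and \eqref{eq:goal} holds for $\tilde\vm$.
\end{proof}

\subsection{The scaling law and its consequences}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $P\ge1$, Theorem \ref{thm:lower} gives $\mathcal E_\eps\ge\eps(P-1)+cP^{-3}\ge c\eps^{3/4}$ for $\eps\le1$. Together with Theorem \ref{thm:upper}, this proves the claim for $\mathcal G_L$. The claim for $\mathcal F_L$ follows from Lemma \ref{lem:diffuse}.
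\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:width}]
After rescaling, $P\le CL^{1/4}$, and both integrals in \eqref{eq:ineq} are at most $CL^{-3/4}$. The second term in \eqref{eq:ineq} is thus at most $CL^{-1/4}$, and for large $L$ the first term is at least $c/2$. This forces $P\ge cL^{1/4}$ and $\int_\Omega|E\vu-\vm\otimes\vm|^2\dd\vx\ge cL^{-3/4}$. Scaling back gives the claims.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:planar}]
Let $\Omega\coloneqq\omega\times(0,1)$. Extend a planar state to $\Omega$ independently of $x_3$, with vanishing third components. If $\vh$ is its planar stray field, then $\one_{(0,1)}(x_3)(\one_\omega\vm+\vh,0)$ is divergence free in $\Rt$. By \eqref{eq:dual}, $\inf\mathcal E_\eps\le\inf\mathcal E_\eps^{\rm2d}$, which gives the lower bound.

Conversely, perform the construction of Theorem \ref{thm:upper} with the axes $\ve_1$ and $\ve_2$. The fields $\vu$, $\tilde\vm$, and $\bs\beta$ have vanishing third components, and $\bs\beta$ is divergence free on almost every plane of constant $x_3$. By Fubini's theorem and the planar version of \eqref{eq:dual}, some section has energy at most $C\eps^{3/4}$.
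\end{proof}

\subsection{Necessity of the assumptions}
\label{subsec:examples}
If $\lambda=0$, then $\inf\mathcal G_L\le CL^2\log L$ for $L\ge2$. Indeed, in each maximal dyadic cube in $\Omega$ of side at least $\eps$, take $\vm=(-\partial_2\psi,\partial_1\psi,0)$, where $\psi$ is the distance to the four faces parallel to $\ve_3$. Take $\vm=\ve_1$ in the rest of $\Omega$, which has measure at most $C\eps$. Each generation of cubes has bounded wall area, and the stray-field energy is at most $C\eps$ by \eqref{eq:dual}.

For $\lambda\ne0$, there is a ring-shaped body with $\inf\mathcal G_L\le CL^2$. Consider the closed polygon with consecutive edge vectors
\[
(\va_1,\dots,\va_8)=(\ve_1,\ve_3,\ve_2,-\ve_3,-\ve_1,\ve_3,-\ve_2,-\ve_3),
\]
and let $\Omega$ be its open $\frac14$-neighborhood in the maximum norm. Let $\vp_j$ be the endpoint of the $j$-th edge, with indices modulo $8$. Cut $\Omega$ near $\vp_j$ along the plane through $\vp_j$ with normal $\va_j+\va_{j+1}$, and set $\vm=\va_j$ on the $j$-th piece. Then $\one_\Omega\vm$ is divergence free, so $\vh_\vm=\bs0$. Set $\vu=(\va_1\cdot\vx)\va_1$ on the first piece, and add the affine map
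\[
\big((\va_j+\va_{j+1})\cdot(\vx-\vp_j)\big)(\va_{j+1}-\va_j)
\]
when crossing the $j$-th cut. These eight maps cancel in the pairs $(1,4)$, $(2,7)$, $(3,6)$, and $(5,8)$. Hence $\vu$ is continuous and $E\vu=\vm\otimes\vm$, so the eight walls are the only source of energy.

\end{document}
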